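\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\n}{\mathfrak n}
\newcommand{\ntame}{\mathfrak n_{\mathrm{tame}}}
\newcommand{\nwild}{\mathfrak n_{\mathrm{wild}}}
\newcommand{\Dif}{\mathfrak D}
\newcommand{\red}{\mathrm{red}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Gal}{Gal}
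\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Unconditional lower bounds for conductors of hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Jacobian of a hyperelliptic curve of genus $g$ over $\Q$ has conductor at least $c^g$, where $c>1$ is an absolute, effectively computable constant. Mestre obtained a bound of this shape under the Hasse--Weil conjecture. We assume no conjecture, and nothing about the reduction of the curve. It follows that only finitely many hyperelliptic curves over $\Q$, of all genera taken together, have a given conductor. Both results extend to the curves $y^n=f(x)$. If the Jacobian is semistable at $2$ and the Weierstrass points form $o(g)$ Galois orbits, the conductor exceeds $125^g$ for large $g$, which is stronger than Mestre's conditional bound.
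\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a smooth, projective, geometrically connected curve of genus $g\geq1$ over $\Q$, with Jacobian $J$. The conductor of $C$ is the positive integer
\[
N=\prod_p p^{\n_p},
\]
where $\n_p$ is the conductor exponent of $J$ at $p$ (Definition \ref{def:cond}). How small can $N$ be in terms of $g$? Mestre \cite{Mestre} proved that $N>10^g$, for any abelian variety of dimension $g$ over $\Q$, provided that its $L$-function has the analytic continuation and functional equation predicted by the Hasse--Weil conjecture.

That conjecture is open for a general curve of large genus, and little is known without it. Fontaine \cite{Fontaine} and Abrashkin \cite{Abrashkin} proved that $N>1$. The finiteness theorem of Faltings \cite{Faltings} concerns one dimension at a time. As far as we know, it has not been shown that $N$ tends to infinity with $g$, even for hyperelliptic curves.

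In this paper we prove an exponential lower bound, unconditionally, for every hyperelliptic curve over $\Q$. Here is an outline. Each Galois orbit of Weierstrass points defines a number field, and the odd part of its discriminant is controlled by $N$. We show that the $2$-part is also controlled by $N$, up to a factor $2^{49/16}$ for each point. To do so, we follow the clusters around a wildly ramified root until we reach a disc whose preimage has genus proportional to the number of roots that it contains. Comparison with Odlyzko's bounds then puts all but $O(\log N)$ of the Weierstrass points in one fixed number field. From this we deduce that most of $J[8]$ is rational over a fixed field totally ramified at $2$, and that the reduction of $J$ at $2$ is nearly ordinary. If $N$ is small, the result is an abelian variety over $\F_2$ with about $8^g$ points, which the Weil bound forbids.

\subsection{Setup}

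A \emph{hyperelliptic curve} over a field of characteristic $0$ is a curve $C$ of genus $g\geq2$ that is geometrically a double cover of $\PP^1$. We write $\iota$ for the hyperelliptic involution and $W$ for the set of its $2g+2$ geometric fixed points. If $C$ is defined over $\Q$ and $W'\subseteq W$ is Galois-stable, we let $\Q[W']$ be the corresponding \'etale algebra. We write $d_{W'}$ for the absolute value of the discriminant of its maximal order.

All constants implied by $O(\cdot)$ and $\ll$ are absolute and effectively computable. In particular, they do not depend on $g$.

\subsection{Main results}

\begin{theorem}[Theorem \ref{thm:main}]\label{intro:main}
There is an effectively computable constant $c>1$ such that every hyperelliptic curve over $\Q$ of genus $g$ has conductor $N\geq c^g$.
\end{theorem}

\begin{corollary}[Section \ref{sec:cons}]\label{intro:cor}
\leavevmode
\begin{enumerate}
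\item For a suitable $c>1$, the bound $N\geq c^g$ holds for the smooth projective model of every geometrically irreducible curve $y^n=f(x)$ over $\Q$, whatever $n$ and $f$ are.
\item For each $X$, only finitely many curves over $\Q$ of genus at least $2$ that are hyperelliptic, or as in \textup{(1)}, have conductor at most $X$.
\item If $C/\Q$ is hyperelliptic with a rational Weierstrass point, then $\operatorname{rank}J(\Q)\ll\log N$, uniformly in the genus.
\end{enumerate}
\end{corollary}

When the reduction at $2$ is semistable, we obtain good constants. Let $\gamma$ be Euler's constant, so that $(2\pi e^\gamma)^2=125.23\ldots$

\begin{theorem}[Section \ref{sec:ss}]\label{intro:ss}
Let $C/\Q$ be hyperelliptic of genus $g$, with $J$ semistable at $2$. Let $r$ be the number of Galois orbits on $W$.
\begin{enumerate}
\item If $C$ has a rational Weierstrass point, then $d_W$ divides $2^{2g+1}N$.
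\item We have $\log N\geq 2g\log(2\pi e^\gamma)-O(r^{2/3}g^{1/3})$.
\item If $C$ is given by $y^2=f(x)$ with $f$ irreducible of degree $2g+1\geq7$, then $N>11^g$.
\end{enumerate}
\end{theorem}

\begin{remark}
The constant $c$ given by our proof of Theorem \ref{intro:main} is extremely close to $1$. Thus we obtain Mestre's order of growth for all hyperelliptic curves, but his constant only for those covered by Theorem \ref{intro:ss}(2), with $g$ large and $r/g$ small, and by Theorem \ref{intro:ss}(3). The problem for arbitrary curves and abelian varieties remains open.
\end{remark}

\subsection{Related work}

The strategy of comparing ramification bounds with Odlyzko's bounds, and then counting points over a finite field, is due to Fontaine \cite{Fontaine} and Abrashkin \cite{Abrashkin}. Schoof \cite{Schoof} extended it to semistable abelian varieties with one small bad prime.

The closest earlier result that we know is due to Brumer and Kramer \cite{BK1}. Suppose that $A/\Q$ is semistable with good reduction at $\ell$, and that $\Q(A[\ell])$ is an $\ell$-extension of $\Q(\mu_\ell)$. Their result implies that $\dim A$ is at most the number of prime factors of the conductor, counted with multiplicity. We make no assumption on the division fields or on the reduction. Discriminants of the shape found in Theorem \ref{intro:ss}(1) appear for certain abelian surfaces in \cite{BK2}.

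Visser \cite{Visser} bounded the genus of a hyperelliptic curve with rational Weierstrass points in terms of the bad primes of the curve. Those primes need not divide the conductor of the Jacobian. In the opposite direction, Keller and Pagano \cite{KP} recently constructed curves over $\Q$ of unbounded genus with $\log N=O(g)$, so an exponential lower bound is the most one can expect for curves in general.

At odd primes, the link between the conductor and the Galois action on the roots is part of the theory of cluster pictures of Dokchitser, Dokchitser, Maistret and Morgan \cite{DDMM}. At $2$ we combine clusters with the different function of Cohen, Temkin and Trushin \cite{CTT}. Our estimates for fixed points of $\iota$ are in the spirit of Green and Matignon \cite{GM}.

\subsection{Overview}

Section \ref{sec:back} collects background on differents, conductors, clusters and discriminants. Section \ref{sec:local} is local. After treating odd primes, we bound the ramification of the Weierstrass points at $2$ (Theorem \ref{thm:dif}) and the $2$-rank of the reduction (Theorem \ref{thm:rank}). Section \ref{sec:global} contains the global arguments.

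\section{Notation and Background}\label{sec:back}

\subsection{Notation}

We write $G_L$ for the absolute Galois group of a field $L$. If $L$ is a complete discretely valued field, $G_L^w$ denotes the ramification groups in the upper numbering \cite{Serre}.

Throughout, $K$ is the completion of the maximal unramified extension of $\Q_2$, and $\CC_2$ is the completion of $\overline K$. The valuation $v$ on $\CC_2$ is normalized by $v(2)=1$. For finite extensions $K\subseteq L\subseteq L'$, with uniformizers $\varpi_L,\varpi_{L'}$ and different $\Dif_{L'/L}$, put
\[
\sw(L'/L)=v(\Dif_{L'/L})-v(\varpi_L)+v(\varpi_{L'}).
\]
This is non-negative, additive in towers, and zero for tame extensions. Clearly $v(\Dif_{L/K})\leq 1+\sw(L/K)$. The Swan conductor of the permutation representation attached to $L/K$ is $[L:K]\sw(L/K)$. Hence
\begin{equation}\label{eq:break}
\sw(L/K)\leq w\quad\text{if $L$ is fixed by $G_K^w$.}
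\end{equation}

We need two elementary bounds for differents.

\begin{lemma}\label{lem:sw}
For every $\beta\in L'^\times$ we have
\[
\sw(L'/L)\leq\sum_{\sigma\neq1}\min\{1,\,v(\sigma\beta/\beta-1)\},
\]
where $\sigma$ runs over the $L$-embeddings of $L'$ into $\overline K$ other than the inclusion.
\end{lemma}

\begin{proof}
Let $\varpi=\varpi_{L'}$ and $j_\sigma=v(\sigma\varpi/\varpi-1)$. Since $L'/L$ is totally ramified, $\cO_{L'}=\cO_L[\varpi]$ and $\sw(L'/L)=\sum_{\sigma\neq1}j_\sigma$. The inequality $v(\sigma\beta/\beta-1)\geq j_\sigma$ holds for $\varpi$ and for units, hence for all $\beta$.

It remains to see that $j_\sigma\leq1$. Let $\sum a_lT^l$ be the Eisenstein polynomial of $\varpi$. Then $\sigma\varpi/\varpi-1$ is a non-zero root of $\sum_{i\geq1}c_iT^i$, where $c_i=\sum_l\binom li a_l\varpi^l$. The non-zero terms of $c_1$ have distinct valuations, and $i\binom li=l\binom{l-1}{i-1}$. Therefore $v(c_i)\geq v(c_1)-v(i)\geq v(c_1)-(i-1)$. So if $v(T)>1$, the term $c_1T$ has smaller valuation than all the others, and $T$ is not a root.
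\end{proof}

\begin{lemma}\label{lem:jac}
Let $L=K(x_1,\dots,x_n)$ be finite over $K$, with all $v(x_i)>0$. If $\Theta_1,\dots,\Theta_n\in\cO_K[[T_1,\dots,T_n]]$ vanish at $x=(x_i)$, then $\Dif_{L/K}$ divides $\Delta=\det(\partial\Theta_i/\partial T_j)(x)$.
\end{lemma}

\begin{proof}
In $\cO_L\otimes_{\cO_K}\cO_L$, write
\[
0=\Theta_i(x\otimes1)-\Theta_i(1\otimes x)=\sum_ja_{ij}(x_j\otimes1-1\otimes x_j),
\]
where multiplication sends $a_{ij}$ to $(\partial\Theta_i/\partial T_j)(x)$. The element $\det(a_{ij})$ kills every $x_j\otimes1-1\otimes x_j$. In $L\otimes_KL$ it is therefore $1\otimes\Delta$ times the diagonal idempotent $\sum b_i\otimes b_i^\vee$. Here $(b_i)$ is a basis of $\cO_L$ and $(b_i^\vee)$ is the dual basis for the trace. So $\Delta b_i^\vee\in\cO_L$ for all $i$, and the $b_i^\vee$ span $\Dif_{L/K}^{-1}$.
\end{proof}

\subsection{Curves, Jacobians and conductors}\label{sec:cjc}

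Let $L$ be a complete discretely valued field with algebraically closed residue field of characteristic $p$. Let $C/L$ be a curve of genus $g\geq2$, and let $V$ be the rational $\ell$-adic Tate module of its Jacobian $J$, for some $\ell\neq p$.

\begin{definition}\label{def:cond}
The conductor exponent of $C/L$ is $\n=\ntame+\nwild$, where
\[
\ntame=\codim V^{G_L},\qquad \nwild=\int_0^\infty\codim V^{G_L^w}\,dw.
\]
For a curve over $\Q$, the exponent $\n_p$ is computed over the completion of $\Q_p^{\mathrm{nr}}$.
\end{definition}

Write $g=a+t+u$, where $a$, $t$, $u$ are the abelian, toric and unipotent ranks of the special fibre of the N\'eron model. We use the following standard facts \cite{SGA7,BLR,Raynaud}.
\begin{itemize}
\item We have $\ntame=t+2u$. The largest $G_L$-stable subspace of $V$ on which $G_L$ acts unipotently has codimension $2u$.
\item If $p$ is odd and $\Phi$ is the component group, then $J(L)/2J(L)\simeq\Phi/2\Phi$. Also $|J(L)[2]|=2^{2a+t}|\Phi[2]|$, so
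\begin{equation}\label{eq:comp}
|J(L)/2J(L)|\leq2^{\ntame}.
\end{equation}
\item If $X$ is the special fibre of a regular model, then $a$ and $t$ are the abelian and toric ranks of $\Pic^0(X_\red)$. In particular
\begin{equation}\label{eq:pa}
p_a(X_\red)=a+t+u_1,\qquad u_1=\sum_{x\in X_\red}(\delta_x-b_x+1),
\end{equation}
where $\delta_x$ is the $\delta$-invariant and $b_x$ is the number of branches at $x$.
\end{itemize}

If $C$ is hyperelliptic, the Galois module $J[2]$ is the group of even subsets of $W$ modulo complementation.

\subsection{Clusters and the different function}

A hyperelliptic curve over $K$ has an equation $y^2=f(x)$ with $\deg f=2g+2$, since every conic over $K$ has a point. We identify $W$ with the set of roots of $f$. Let $\pi\colon C^\an\to\PP^{1,\an}$ be the double cover of Berkovich curves over $\CC_2$.

Let $\Omega\subset\PP^{1,\an}$ be an open disc or an open annulus, with radii in $|\CC_2^\times|$. We write $k(\Omega)$ for the number of roots in $\Omega$. For a disc, these roots form a \emph{cluster} in the sense of \cite{DDMM}. In residue characteristic $2$, the size of the cluster does not determine the genus lying above the disc, so we record that genus too.

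The \emph{genus} of a subset of $C^\an$ is its first Betti number plus the sum of the genera of the residue curves of its points of type $2$. The whole of $C^\an$ has genus $g$. We write $h(\Omega)$ for the genus of $\pi^{-1}\Omega$. A connected wide open curve of genus $h$ with $e$ ends has Euler characteristic $\chi=2-2h-e$, and we extend $\chi$ additively.

For $z\in\PP^{1,\an}$ of type $2$ or $3$, let $\lambda(z)$ be the valuation of the different of $\pi$ at a point above $z$. Slopes are measured in the usual metric, in which the discs $v(x-b)\geq\tau$ are traversed at unit speed. The following is the degree $2$ case of the results of \cite[Sections 4 and 6]{CTT}, written additively.

\begin{theorem}[Cohen--Temkin--Trushin]\label{thm:ctt}
\leavevmode
\begin{enumerate}
\item The function $\lambda$ is continuous and piecewise affine on intervals, and $0\leq\lambda\leq1$. It vanishes at points with two preimages.
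\item Suppose that $\pi$ induces a separable double cover of residue curves above $z$. Then $\lambda(z)=0$. In a direction where this cover has different exponent $j+1>0$, the slope of $\lambda$ is $j/2$.
\item For $\Omega$ as above,
\[
\chi(\pi^{-1}\Omega)=2\chi(\Omega)-k(\Omega)+2\sum_e\partial_e\lambda,
\]
where $e$ runs over the ends of $\Omega$ and $\partial_e\lambda$ is the slope at $e$ pointing into $\Omega$.
\end{enumerate}
\end{theorem}

\subsection{On discriminants of number fields}

We use two unconditional results on number fields. The first follows from the method of Odlyzko, Serre and Poitou \cite{Odlyzko,Poitou}. The numerical values are weaker than those tabulated in \cite{DyD}.

\begin{theorem}\label{thm:odl}
A number field of degree $n$ and absolute discriminant $d$ satisfies
\[
\log d\geq n\log(4\pi e^\gamma)-O(n^{1/3}).
\]
Moreover, $d^{1/n}$ exceeds $5.6$ if $n=7$, exceeds $6$ if $n=9$, exceeds $6.7$ if $n\geq11$, and exceeds $8.7$ if $n\geq16$.
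\end{theorem}

Below, ``unramified outside $2$'' imposes no condition at infinity.

\begin{theorem}[Jones \cite{Jones}, completing earlier work cited there]\label{thm:jones}
If a number field of degree at most $15$ is unramified outside $2$, then the Galois group of its Galois closure over $\Q$ is a $2$-group.
\end{theorem}

\begin{lemma}\label{lem:sel}
Let $A$ be an \'etale $\Q$-algebra of degree $n$ and absolute discriminant $d$. At most $8^nd$ classes in $A^\times/A^{\times2}$ have even valuation at every odd prime of $A$.
\end{lemma}

\begin{proof}
We may assume that $A$ is a field. The group of units of $\cO_A[1/2]$ modulo squares has order at most $4^n$. So the number of classes is at most $4^n$ times the class number. By Minkowski's bound, the class number is at most the number of ideals of norm at most $\sqrt d$, which is at most $d\,\zeta_A(2)\leq2^nd$.
\end{proof}

\section{Weierstrass points over local fields}\label{sec:local}

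\subsection{Odd places}

\begin{proposition}\label{prop:odd}
Let $C/\Q$ be hyperelliptic and let $p$ be odd. Then $v_p(d_W)\leq\frac{g+1}{g-1}\,\n_p$. If $C$ has a rational Weierstrass point, then $v_p(d_W)\leq\n_p$.
\end{proposition}

\begin{proof}
The integer $v_p(d_W)$ is the Artin conductor of the permutation representation on $W$. For a subgroup $H$ of the Galois group, let $r(H)$ be its number of orbits on $W$.

A class in $J[2]^H$ is represented by an even subset that each element of $H$ either preserves or sends to its complement. If some orbit of $H$ has odd size, the second possibility cannot occur. In that case
\begin{equation}\label{eq:orbits}
\codim J[2]^H=2g+2-r(H).
\end{equation}
Take $\ell=2$. A wild ramification group acts through a finite group of odd order, so its invariants in $V$ and in $J[2]$ have the same dimension. By \eqref{eq:orbits}, the wild parts of $v_p(d_W)$ and $\n_p$ agree, as in \cite{DDMM}.

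Let $I$ be the inertia group. The tame part of $v_p(d_W)$ is $2g+2-r(I)$, and $\ntame\geq\codim J[2]^I$. If $I$ has an orbit of odd size, then \eqref{eq:orbits} gives $v_p(d_W)\leq\n_p$. Otherwise $r(I)\leq g+1$. The $I$-stable subsets contribute $r(I)-1$ to $\dim J[2]^I$, and $I$ has only one quadratic character, so $\dim J[2]^I\leq r(I)$. Hence $v_p(d_W)\leq\n_p+2$ and $\n_p\geq g-1$, which gives the claim.
\end{proof}

\subsection{Regular models at $2$}\label{sec:reg}

For the rest of Section \ref{sec:local}, $C$ is a hyperelliptic curve over $K$. Let $L/K$ be finite. Let $\cX$ be the minimal regular model of $C_L$, with special fibre $X=\sum m_EE$, and let $u$ be the unipotent rank over $L$.

Let $X^\circ\subseteq X$ be the set of smooth points and ordinary double points of the scheme $X$. Let $\Gamma$ be the graph whose vertices are the components of multiplicity one and whose edges are the double points in $X^\circ$. Writing $\widetilde E$ for the normalization of $E$, put
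\[
g^\circ=b_1(\Gamma)+\sum_{m_E=1}g(\widetilde E).
\]

\begin{lemma}\label{lem:reg}
We have $g^\circ\geq g-4u$. The curves $\widetilde E$ with $m_E=1$ have, in total, at most $8u$ points lying over $X\setminus X^\circ$.
\end{lemma}

\begin{proof}
Write $X=X_1+Z$, where $X_1$ is the sum of the components of multiplicity one. Let $\omega$ be the relative canonical class. By minimality, $\omega\cdot E\geq0$ for all $E$. Adjunction for $X$ and $X_\red$, together with \eqref{eq:pa}, gives
\[
2(u-u_1)=\sum_E(m_E-1)\,\omega\cdot E-X_\red^2,
\qquad
-X_\red^2=\sum_{\{E,E'\}}\frac{(m_E-m_{E'})^2}{m_Em_{E'}}\,E\cdot E'.
\]
For $m\geq2$ we have $m\leq2(m-1)$ and $m\leq4(m-1)^2/m$. It follows that
\begin{equation}\label{eq:Z}
\omega\cdot Z\leq4(u-u_1),\qquad \omega\cdot Z+X_1\cdot Z\leq8(u-u_1).
\end{equation}

\textbf{Case 1:} Assume that $X_1=0$. Then $2g-2=\omega\cdot Z\leq4u$. So $u\geq1$ and $g\leq2u+1\leq4u$, and both claims hold.

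\textbf{Case 2:} Assume that $X_1\neq0$. Since $X_1^2=-X_1\cdot Z$, adjunction and \eqref{eq:Z} give
\[
h^1(\cO_{X_1})=h^0(\cO_{X_1})+g-1-\tfrac12(\omega\cdot Z+X_1\cdot Z)\geq g-4(u-u_1).
\]
Let $x$ be a singular point of $X_\red$ that is not an ordinary double point. The singularity is planar, so $\delta_x\geq b_x(b_x-1)/2$, and $\delta_x\geq b_x$ if $b_x\leq2$. Therefore
\begin{equation}\label{eq:delta}
b_x\leq\delta_x\leq3(\delta_x-b_x+1).
\end{equation}
Every singular point of $X_1$ outside $X^\circ$ is such a point. Normalizing $X_1$ at these points lowers $h^1$ by at most $3u_1$, and produces a nodal curve with $h^1=g^\circ$. Hence $g^\circ\geq g-4u$.

Finally, at most $X_1\cdot Z\leq8(u-u_1)$ branches of $X_1$ meet $Z$. By \eqref{eq:delta}, at most $3u_1$ further branches pass through points outside $X^\circ$.
\end{proof}

Let $L^{\mathrm t}$ be the maximal tame extension of $L$.

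\begin{corollary}\label{cor:discs}
Let $D_1,\dots,D_n$ be disjoint open discs containing no point of $\PP^1(L^{\mathrm t})$. Then $\sum h(D_i)\leq4u$.
\end{corollary}

\begin{proof}
The graph $\Gamma$ embeds in $C^\an$ as a subset of genus $g^\circ$. A vertex $E$ maps to the point $z_E$ of type $2$ that reduces to the generic point of $E$. An edge maps to the skeleton of the formal fibre of the double point. That fibre is an annulus $0<v(\xi)<v(\varpi_L)$, because the completed local ring is $\cO_L[[\xi,\eta]]/(\xi\eta-\varpi_L)$.

By Hensel's lemma, $z_E$ is a limit of $L$-points in distinct residue classes. In the same way, a point of an edge with $v(\xi)\in v(L^{\mathrm t\times})$ is a limit of $L^{\mathrm t}$-points. Such points are dense in the edge. So $\Gamma$ lies in the closure of $C(L^{\mathrm t})$, and it is disjoint from each open set $\pi^{-1}D_i$. Cycles supported on disjoint subgraphs of a skeleton are independent. Thus $g^\circ+\sum h(D_i)\leq g$, and Lemma \ref{lem:reg} applies.
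\end{proof}

\subsection{Ramification of the roots at $2$}

We first show that a very wildly ramified root belongs to a cluster that carries a proportional amount of genus.

\begin{proposition}\label{prop:cluster}
Let $L/K$ be finite, and let $\alpha$ be a root with $\sw(L(\alpha)/L)>33/16$. Then $\alpha$ lies in an open disc $D$ that contains no point of $\PP^1(L^{\mathrm t})$ and satisfies $k(D)\leq100\,h(D)$.
\end{proposition}

\begin{proof}
Let $L'$ be the maximal tame subextension of $L(\alpha)/L$. Choose $b\in L'$ so that $\rho=v(\alpha-b)$ is maximal. The residue field is algebraically closed, so $\rho\notin v(L'^\times)$. Since $[L(\alpha):L']$ is a power of $2$, it follows that $\rho\notin v(L^{\mathrm t\times})$. Hence, for $\tau\geq\rho$, the disc
\[
D_\tau=\{z: v(z-\alpha)>\tau\}
\]
contains no point of $\PP^1(L^{\mathrm t})$.

Write $k(\tau)=k(D_\tau)$ and $h(\tau)=h(D_\tau)$. These are non-increasing step functions. Let $\lambda(\tau)$ be the value of $\lambda$ at the boundary point of $D_\tau$. Lemma \ref{lem:sw}, applied to $L(\alpha)/L'$ and $\beta=\alpha-b$, gives
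\begin{equation}\label{eq:I}
\frac{33}{16}<\sum_{\alpha'\in D_\rho\cap W,\ \alpha'\neq\alpha}\min\{1,\,v(\alpha'-\alpha)-\rho\}=\int_\rho^{\rho+1}(k(\tau)-1)\,d\tau=:I.
\end{equation}

The set $\pi^{-1}D_\tau$ is connected, since $D_\tau$ contains a root, and it has one or two ends. By Theorem \ref{thm:ctt}, for all but finitely many $\tau$ one of the following holds.
\begin{itemize}
\item There is one end, and $k-1=2h+2\lambda'$.
\item There are two ends, $\lambda=\lambda'=0$, and $k-1=2h+1$.
\end{itemize}
Let $\tau_1$ be the infimum of those $\tau\in(\rho,\rho+1)$ for which the second alternative holds with $h(\tau)=0$. If there are none, put $\tau_1=\rho+1$. On $(\rho,\tau_1)$ we have $k-1\leq3h+2\lambda'$. If $\tau_1<\rho+1$, then $\lambda(\tau_1)=0$, and $k\leq2$ beyond $\tau_1$. Since $0\leq\lambda\leq1$, in either case
\[
I\leq2+3\int_\rho^{\rho+1}h(\tau)\,d\tau.
\]
By \eqref{eq:I}, $I-2>I/33$. So $99h(\tau)>k(\tau)-1$ on some interval. For rational $\tau$ in that interval, $D=D_\tau$ has the required properties.
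\end{proof}

\begin{theorem}\label{thm:dif}
Every hyperelliptic curve over $K$ satisfies
\[
\sum_{P\in W}\max\Bigl\{0,\ v(\Dif_{K(P)/K})-\frac{49}{16}\Bigr\}\leq200\,\nwild.
\]
\end{theorem}

\begin{proof}
Let $L/K$ be finite, with unipotent rank $u(L)$. For each root with $\sw(L(\alpha)/L)>33/16$, choose a disc as in Proposition \ref{prop:cluster}. The maximal discs among those chosen are disjoint and cover these roots. Corollary \ref{cor:discs} therefore gives
\begin{equation}\label{eq:count}
\#\{P\in W:\sw(L(P)/L)>33/16\}\leq400\,u(L).
\end{equation}

Fix a finite Galois extension $M/K$ over which $J$ is semistable. For $w>0$, let $L_w$ be the subfield of $M$ fixed by $G_K^w$. The group $G_{L_w}=G_MG_K^w$ acts unipotently on the $G_K$-stable subspace $V^{G_K^w}$. So $2u(L_w)\leq\codim V^{G_K^w}$. By additivity and \eqref{eq:break},
\[
\sw(L_w(P)/L_w)=\sw(L_w(P)/K)-\sw(L_w/K)\geq\sw(K(P)/K)-w.
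\]
Applying \eqref{eq:count} to $L_w$, we find
\[
\#\{P\in W:\sw(K(P)/K)>33/16+w\}\leq200\,\codim V^{G_K^w}.
\]
Integrate over $w>0$ and use $v(\Dif_{K(P)/K})\leq1+\sw(K(P)/K)$.
\end{proof}

\subsection{The $2$-rank of the reduction}

We now use the notation of Section \ref{sec:reg} with $L=K$. The involution $\iota$ acts on $\cX$. We first examine Weierstrass points that specialize to mild points of a model.

\begin{lemma}\label{lem:node}
Consider a regular model of $C$ on which $\iota$ acts, and a point $x$ of its special fibre fixed by $\iota$.
\begin{enumerate}
\item Suppose that $x$ is smooth, or is an ordinary double point whose branches are preserved by $\iota$. Then every $P\in W$ specializing to $x$ has $v(\Dif_{K(P)/K})\leq1$.
\item Suppose that $x$ is an ordinary double point whose branches are exchanged. Then the points of $W$ specializing to $x$ form at most one Galois orbit, of size $2$.
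\item Suppose that $x$ is an ordinary double point, with completed local ring $\cO_K[[\xi,\eta]]/(\xi\eta-2)$. Suppose that $\iota$ preserves the branch $\eta=0$, and that $\iota(\xi)-\xi$ has finite order $j+1\geq2$ on it. Then at least $j-2$ points $P\in W$ specialize to $x$ and satisfy $0<v(\xi(P))<1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The derivative of $\iota$ at $P$ is $-1$. If $x$ is smooth with coordinate $\xi$, then $\iota(\xi)-\xi$ vanishes at $P$ with derivative $-2$. If $x$ is a double point with coordinates as in (3), write $\iota(\xi)=\xi(1+\Theta)$. Then $\Theta(P)=0$ and $(\xi\,d\Theta/d\xi)(P)=-2$. So the Jacobian determinant of $(\xi\eta-2,\Theta)$ at $P$ is $\pm2$. In both cases Lemma \ref{lem:jac} applies.

(2) Here $\iota(\xi)$ is a unit times $\eta$. The quotient of the completed local ring by $\iota(\xi)-\xi$ is thus a discrete valuation ring, in which $2=\xi\eta$ has valuation $2$.

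(3) Regard $\Theta=\iota(\xi)/\xi-1$ as a Laurent series on the annulus $0<v(\xi)<1$. Its zeros are the points of $W$ in this annulus, and they are simple by the computation in (1). Let $v_\tau$ be the Gauss valuation with $v_\tau(\xi)=\tau$, and put $\mu(\tau)=v_\tau(\Theta)$.

We claim that $\mu\leq1$. For any Laurent series $\Psi$ on the annulus, $v_\tau(\iota\Psi-\Psi)\geq v_\tau(\Psi)+\mu(\tau)$. The relation $(1+\Theta)(1+\iota\Theta)=1$ can be written
\[
2\Theta=-(\iota\Theta-\Theta)-\Theta\,\iota\Theta.
\]
Hence $1+\mu\geq2\mu$, as claimed.

For small $\tau$ we have $\mu(\tau)=j\tau$, and the slope of $\mu$ drops by one at each zero of $\Theta$. If $k$ zeros have $v(\xi)<1/2$, then $(j-k)/2\leq\mu(1/2)\leq1$.
\end{proof}

Let $\widetilde X$ be the normalization of $X_\red$. We write $\rk_2$ for the $2$-rank of an abelian variety, or of the Jacobian of a smooth curve, in characteristic $2$.

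\begin{theorem}\label{thm:rank}
Let $\nu$ be the number of $P\in W$ for which $K(P)$ is not obtained from $K$ by at most three successive quadratic extensions. Then
\[
\rk_2\Pic^0(\widetilde X)\geq g-32\,\ntame-\tfrac32\nu.
\]
\end{theorem}

\begin{proof}
Call the points counted by $\nu$ \emph{exceptional}. Let $E$ be a component with $m_E=1$ and $g(\widetilde E)>0$. The residue curve at $\pi(z_E)$ is rational. So $z_E$ is the only point above $\pi(z_E)$, and $\widetilde E\to\PP^1$ is a separable double cover with involution $\iota$. For a ramification point $q\in\widetilde E$, let $j_q+1$ be the different exponent, so that $j_q$ is odd. The Riemann--Hurwitz and Deuring--Shafarevich formulas give
\begin{equation}\label{eq:DS}
g(\widetilde E)-\rk_2\widetilde E=\sum_q\frac{j_q-1}2.
\end{equation}
We bound the sum of the right-hand side over all such $E$, in two parts.

\textbf{Case 1:} Assume that $q$ lies over a point $x\in X^\circ$ and that $j_q\geq3$. If $x$ is smooth, blow it up. In either case we obtain a double point as in Lemma \ref{lem:node}(3), with $q$ as the branch $\eta=0$. This gives at least $j_q-2\geq(j_q-1)/2$ points $P\in W$ with $0<v(\xi(P))<1/2$. They have degree at least $3$ over $K$, and $v(\Dif_{K(P)/K})\leq1$ by Lemma \ref{lem:node}(1).

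Every quadratic extension in question is wildly ramified. So a tower of $i\geq2$ of them has different of valuation at least $2(1-2^{-i})>1$. Hence these points $P$ are exceptional. The half-annuli attached to distinct $q$ are disjoint, so this case contributes at most $\nu$.

\textbf{Case 2:} Assume that $q$ lies over $X\setminus X^\circ$. By Lemma \ref{lem:reg}, there are at most $8u$ such $q$. Infinitely many directions at $z_E$ contain $K$-points, so the same is true at $\pi(z_E)$. Thus $\pi(z_E)$ is a vertex of the Bruhat--Tits tree of $\PP^1_K$, and $q$ determines an oriented edge at that vertex. Choose a $K$-rational coordinate $x$ on $\PP^1$ in which the vertex is the Gauss point and the edge points towards $v(x)>0$.

Put $\Omega_\tau=\{0<v(x)<\tau\}$, and let $\lambda(\tau)$ be the value of $\lambda$ along the skeleton. Each component of $\pi^{-1}\Omega_\tau$ has at least two ends, so $\chi(\pi^{-1}\Omega_\tau)\leq0$. By Theorem \ref{thm:ctt},
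\[
2\lambda'(\tau)=j_q-k(\Omega_\tau)-\chi(\pi^{-1}\Omega_\tau)\geq j_q-k(\Omega_\tau)
\]
for all but finitely many $\tau$. Integrating over $(0,1/8)$ and using $\lambda\leq1$ gives $k(\Omega_{1/8})\geq j_q-16$.

The roots in $\Omega_{1/8}$ have degree greater than $8$ over $K$, so they are exceptional. Distinct $q$ give distinct oriented edges, and hence disjoint annuli $\Omega_{1/8}$. This case therefore contributes at most $(\nu+15\cdot8u)/2$.

By Lemma \ref{lem:reg} and $b_1(\Gamma)\leq t$, the genera of the $\widetilde E$ with $m_E=1$ sum to at least $g-t-4u$. With \eqref{eq:DS}, their $2$-ranks sum to at least $g-t-64u-\frac32\nu$. Finally, $t+64u\leq32\,\ntame$.
\end{proof}

\section{Lower bounds for the conductor}\label{sec:global}

In this section, $C$ is a hyperelliptic curve over $\Q$ of genus $g$ and conductor $N$.

\subsection{Galois orbits of Weierstrass points}

\begin{definition}
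Let $W_0$ be the set of $P\in W$ such that $\Q(P)$ has degree at most $15$ and is unramified outside $2$. Let $W_1=W\setminus W_0$.
\end{definition}

\begin{proposition}\label{prop:W1}
We have $|W_1|\ll\log N$ and $\log d_{W_1}\ll\log N$.
\end{proposition}

\begin{proof}
Let $W'\subseteq W$ be Galois-stable. Then $v_2(d_{W'})=\sum_{P\in W'}v(\Dif_{K(P)/K})$. By Proposition \ref{prop:odd}, the odd part of $d_W$ divides $N^3$. With Theorem \ref{thm:dif}, this gives
\begin{equation}\label{eq:disc}
d_{W'}\leq2^{49|W'|/16}N^{200}\leq8.4^{|W'|}N^{200}.
\end{equation}
Take $W'$ to be the union of the orbits of size at least $16$. Theorem \ref{thm:odl} gives $d_{W'}\geq8.7^{|W'|}$, so $|W'|\ll\log N$.

Every other orbit in $W_1$ has size at most $15$ and contributes a factor of at least $3$ to the odd part of $d_W$. There are thus $O(\log N)$ such orbits. The bound on $d_{W_1}$ now follows from \eqref{eq:disc}.
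\end{proof}

\subsection{Division points}

Let $F_1$ be the compositum of all number fields of degree at most $15$ that are unramified outside $2$. Let $F_{i+1}$ be the compositum of all quadratic extensions of $F_i$ that are unramified outside $2$. These fields do not depend on $C$.

By Hermite's theorem and Theorem \ref{thm:jones}, each $F_i$ is a finite Galois extension of $\Q$, unramified outside $2$, whose group is a $2$-group. It contains $\mu_8$, and every point of $W_0$ is rational over it. Moreover, $F_i$ is totally ramified at $2$. Otherwise an inertia group would lie in a subgroup of index $2$, and there would be a quadratic field unramified at every prime.

\begin{lemma}\label{lem:kummer}
Let $F$ be a number field unramified outside $2$, and let $\delta\colon J(F)\to H^1(F,J[2])$ be the Kummer map.
\begin{enumerate}
\item The points $x$ for which $\delta(x)$ is unramified at all odd places form a subgroup of index at most $N^{[F:\Q]}$.
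\item If $P_0\in W$ is rational over $F$, then $J[2]$ is a direct summand of the $G_F$-module $\F_2^{W\setminus\{P_0\}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\mathfrak p$ be a place above an odd prime $p$. The restriction of $\delta(x)$ to inertia at $\mathfrak p$ depends only on the class of $x$ modulo $2$ over the completion of $F_{\mathfrak p}^{\mathrm{nr}}=\Q_p^{\mathrm{nr}}$. By \eqref{eq:comp}, there are at most $2^{\n_p}$ such classes. There are at most $[F:\Q]$ places above $p$.

(2) The module $J[2]$ is the group of even subsets of $W\setminus\{P_0\}$, and this set has odd size.
\end{proof}

\begin{proposition}\label{prop:div}
Suppose that $W_0\neq\emptyset$. For $i=1,2,3$, the subgroup $J(F_i)[2^i]$ has index at most $N^{O(1)}$ in $J[2^i]$.
\end{proposition}

\begin{proof}
The even subsets of $W_0$ give a subgroup of $J(F_1)[2]$ of index at most $2^{|W_1|}$ in $J[2]$. So the case $i=1$ follows from Proposition \ref{prop:W1}.

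Assume the result for some $i\leq2$. Put $F=F_i$ and fix $P_0\in W_0$. By Lemma \ref{lem:kummer}(2), we have a split injection
\[
H^1(F,J[2])\hookrightarrow\Hom\bigl(G_F,\F_2^{W_0\setminus\{P_0\}}\bigr)\oplus A^\times/A^{\times2},\qquad A=F\otimes\Q[W_1],
\]
which is compatible with restriction to subgroups of $G_F$. Write $\delta=(\delta_0,\delta_1)$ accordingly.

By Lemma \ref{lem:kummer}(1), there is a subgroup $B$ of $J(F)[2^i]$, of index at most $N^{[F:\Q]}$, on which $\delta_0$ and $\delta_1$ are unramified at all odd places. In particular, the classes in $\delta_1(B)$ have even valuation at all odd primes of $A$.

The algebra $A$ has degree $[F:\Q]\,|W_1|$, and its discriminant divides $d_F^{|W_1|}d_{W_1}^{[F:\Q]}$, where $d_F$ is the discriminant of $F$. Since $F$ is a fixed field, Lemma \ref{lem:sel} and Proposition \ref{prop:W1} show that $|\delta_1(B)|\leq N^{O(1)}$. So $B'=B\cap\ker\delta_1$ has index at most $N^{O(1)}$ in $J[2^i]$.

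For $x\in B'$, the homomorphism $\delta_0(x)$ is unramified outside $2$, so it vanishes on $G_{F_{i+1}}$. Therefore $\delta(x)$ becomes trivial over $F_{i+1}$, that is, $x\in2J(F_{i+1})$. It follows that
\[
|J(F_{i+1})[2^{i+1}]|\geq|B'|\cdot|J(F_1)[2]|,
\]
which proves the result for $i+1$.
\end{proof}

\subsection{The general bound}

\begin{theorem}\label{thm:main}
Every hyperelliptic curve over $\Q$ satisfies $g\ll\log N$.
\end{theorem}

\begin{proof}
Let $\cX$ be the minimal regular model of $C$ over $\Z_2$. Let $X$ be its geometric special fibre and $\widetilde X$ the normalization of $X_\red$. The base change of $\cX$ to $\cO_K$ is the minimal regular model of $C_K$.

\textbf{Case 1:} Assume that $W_0=\emptyset$. Then $2g+2=|W_1|\ll\log N$ by Proposition \ref{prop:W1}.

\textbf{Case 2:} Assume that $X$ has no component of multiplicity one. Then Lemma \ref{lem:reg} gives $g\leq4u\leq2\n_2$.

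\textbf{Case 3:} Assume that $W_0\neq\emptyset$ and that $X$ has a component of multiplicity one, so that $C(K)\neq\emptyset$. The variety $\Pic^0(\widetilde X)$ descends to an abelian variety $\mathcal B$ over $\F_2$ of dimension at most $g$. Put $s=\rk_2\mathcal B$.

For $P\in W_0$, Theorem \ref{thm:jones} shows that $K(P)/K$ has degree at most $8$ and lies in a Galois $2$-extension. It is therefore a tower of at most three quadratic extensions. Theorem \ref{thm:rank} and Proposition \ref{prop:W1} give
\begin{equation}\label{eq:ord}
s\geq g-32\,\n_2-\tfrac32|W_1|\geq g-O(\log N).
\end{equation}

Since $F_3$ is totally ramified at $2$, some lift $\phi\in G_{\Q_2}$ of Frobenius acts trivially on $F_3$. Consider the $\phi$-equivariant maps of \'etale cohomology groups
\[
J[8]\otimes\mu_8^{-1}\simeq H^1(C_{\overline K},\Z/8)\longleftarrow H^1(X,\Z/8)\longrightarrow H^1(\widetilde X,\Z/8)\simeq\Hom\bigl(\mathcal B(\overline\F_2)[8],\Z/8\bigr).
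\]

The left arrow is injective. Indeed, by proper base change its source classifies $\Z/8$-torsors on $\cX_{\cO_K}$. Such a torsor is trivial along a section, because $\cO_K$ is strictly henselian. If it is trivial on $C_{\overline K}$, then on $C_K$ it comes from a character of $G_K$, and evaluation at a $K$-point shows that this character is trivial. The torsor is then trivial on the normal scheme $\cX_{\cO_K}$.

The right arrow is surjective, because the cokernel of the map from $\Z/8$ to its direct image from $\widetilde X$ is supported at finitely many points.

By Proposition \ref{prop:div} and the inclusion $\mu_8\subset F_3$, the subgroup fixed by $\phi$ has index at most $N^{O(1)}$ in the leftmost group. The same then holds in every $\phi$-stable subquotient, and in particular in the rightmost group. That group has order $8^s$. Its $\phi$-fixed subgroup has order $|\mathcal B(\F_2)[8]|$, since the invariants and coinvariants of an automorphism of a finite abelian group have the same order. By the Weil bound,
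\[
8^s\leq N^{O(1)}\,|\mathcal B(\F_2)|\leq N^{O(1)}(1+\sqrt2)^{2g}.
\]
Together with \eqref{eq:ord}, this gives $\bigl(8/(3+2\sqrt2)\bigr)^g\leq N^{O(1)}$. As $3+2\sqrt2<8$, the theorem follows.
\end{proof}

\subsection{Curves that are semistable at $2$}\label{sec:ss}

\begin{proof}[Proof of Theorem \ref{intro:ss}]
By \cite{DM}, the minimal regular model of $C_K$ is semistable. So $X=X^\circ$, the graph $\Gamma$ is the dual graph of $X$, and $\n_2=t=b_1(\Gamma)$.

Let $e$ be the number of double points whose branches are exchanged by $\iota$. A quadratic extension of $K$ has discriminant exponent at most $3$. Hence Lemma \ref{lem:node}(1) and (2) give
\[
v_2(d_W)\leq\#\{P\in W:P\notin C(K)\}+e.
\]
The involution $\iota$ acts as $-1$ on $H_1(\Gamma,\Q)$. So its fixed locus in $\Gamma$ contains no cycle, and by the Lefschetz formula it has $t+1$ connected components. Each of the $e$ double points gives an isolated fixed point at the middle of an edge. Thus $e\leq t+1$, and $e\leq t$ if $\iota$ fixes a vertex.

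(1) A rational Weierstrass point specializes to a smooth point of $X$, and so gives a fixed vertex. Therefore $v_2(d_W)\leq2g+1+\n_2$. Proposition \ref{prop:odd} handles the odd primes.

(2) In general $v_2(d_W)\leq2g+3+\n_2$, so Proposition \ref{prop:odd} gives
\[
d_W\leq2^{2g+3}N^{(g+1)/(g-1)}.
\]
Apply Theorem \ref{thm:odl} to each of the $r$ orbits. By concavity of the cube root,
\[
\log d_W\geq(2g+2)\log(4\pi e^\gamma)-O(r^{2/3}g^{1/3}).
\]
Comparing the two estimates proves the claim.

(3) By (1), $N\geq(d_W^{1/n}/2)^n$ with $n=2g+1$, and $d_W$ is the discriminant of a field of degree $n$. Theorem \ref{thm:odl} gives $N>2.8^7>11^3$ for $g=3$, and $N>3^9>11^4$ for $g=4$. For $g\geq5$ it gives $N>3.35^{2g+1}>11^g$.
\end{proof}

\subsection{Consequences}\label{sec:cons}

\begin{proof}[Proof of Corollary \ref{intro:cor}]
(1) We may assume that $c\leq2$ in Theorem \ref{intro:main}. The action of $\mu_n$ on $y$ splits the Jacobian, up to isogeny over $\Q$, as $\prod_{d\mid n}J_d$. Here $\mu_n$ acts on the Tate module of $J_d$ through characters of exact order $d$. Conductors are isogeny invariants and are multiplicative in products, so it suffices to treat each $J_d$.

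We have $J_1=0$. If $n$ is even, $J_2$ is isogenous to the Jacobian of $y^2=f(x)$. This is zero, an elliptic curve, or a hyperelliptic Jacobian, so it satisfies the bound.

Now let $d\geq3$. Choose a prime $p$ that ramifies in $\Q(\mu_d)$, and an element of inertia at $p$ that acts non-trivially on $\mu_d$. This element permutes the $\mu_n$-eigenspaces of the Tate module of $J_d$ and preserves none of them. Its fixed space therefore has at most half the dimension. So the conductor exponent of $J_d$ at $p$ is at least $\dim J_d$, and the conductor is at least $2^{\dim J_d}$.

(2) The genus is bounded in terms of $X$. For each genus, the theorems of Faltings \cite{Faltings} and Torelli leave finitely many curves whose Jacobians have good reduction at all primes greater than $X$.

(3) By Lemma \ref{lem:kummer} with $F=\Q$, the group $J(\Q)/2J(\Q)$ embeds in $A^\times/A^{\times2}$, where $A=\Q[W\setminus\{P_0\}]$. A subgroup of index at most $N$ consists of classes with even valuation at all odd primes. By Lemma \ref{lem:sel} and \eqref{eq:disc},
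\[
|J(\Q)/2J(\Q)|\leq8^{2g+1}\,8.4^{2g+2}\,N^{201}.
\]
Theorem \ref{thm:main} shows that the right-hand side is at most $N^{O(1)}$.
\end{proof}

\end{document}
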